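\documentclass[12pt]{amsart}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mm}{\mathfrak m}

\begin{document}
\title{The very general deformation of a compact K\"ahler manifold is K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a proper holomorphic submersion onto a connected complex manifold, and suppose that one fiber is K\"ahler. We show that all fibers are K\"ahler outside a countable union of locally closed complex submanifolds of positive codimension. Over a curve, at most countably many fibers are therefore non-K\"ahler. This proves a conjecture of Demailly and P\u aun over one-dimensional bases, and proves it over arbitrary bases with locally closed exceptional sets. The proof rests on a new K\"ahler criterion for arbitrary compact complex manifolds, in terms of the blow-up of the diagonal.
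\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines how far the K\"ahler property spreads in a holomorphic family. By a \emph{family} we mean a proper holomorphic submersion $\pi:X\to S$ with connected fibers $X_t$. Demailly and P\u aun predicted the following answer \cite[Conjecture 5.1]{DP04}.

\begin{conj}\label{conj:DP}
Let $\pi:X\to S$ be a family over an irreducible base, one fiber of which is K\"ahler. Then there is a countable union $\Sigma\subsetneq S$ of analytic subsets such that $X_t$ is K\"ahler for all $t\notin\Sigma$. Moreover, the K\"ahler cones of these fibers are invariant under parallel transport by the $(1,1)$-part of the Gauss--Manin connection.
\end{conj}

The conjecture concerns the standing hypothesis of the theorems on invariance of plurigenera. Deng, Ning, Wang and Zhou proved invariance for K\"ahler families with nef canonical bundles \cite{DNWZ}. Li, P\u aun, Wang and Zhou removed the nefness assumption \cite{LPWZ}, and Hu and Liu obtained a logarithmic version for families of compact K\"ahler manifolds \cite{HL}. These theorems apply where the fibers are already known to be K\"ahler.

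By Kodaira--Spencer \cite{KS60}, the set of $t$ for which $X_t$ is K\"ahler is open in the Euclidean topology. By Hironaka \cite{Hir62}, it need not be closed. Demailly and P\u aun proved the assertion on K\"ahler cones assuming that every fiber is K\"ahler \cite[Theorem 0.9]{DP04}. Limits of projective and Moishezon manifolds were studied, by means of divisors, by Popovici \cite{Pop13}, Barlet \cite{Bar15} and Rao--Tsai \cite{RT21}. Koll\'ar used Seshadri's criterion to prove Zariski openness results for projectivity \cite{Kol21}. In the transcendental setting there are results for tori \cite{Cat04} and for hyperk\"ahler manifolds \cite{Per19,SV24}, which depend on the special geometry of these manifolds.

Call a subset of a complex manifold \emph{thin} if it lies in a countable union of locally closed complex submanifolds of positive codimension. Our main theorem reads as follows.

\begin{thm}[=Theorem \ref{thm:main}]\label{thm:intro}
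Let $\pi:X\to S$ be a family over a connected complex manifold, one fiber of which is K\"ahler. There is a thin set $\Sigma\subset S$ such that $X_t$ is K\"ahler for all $t\notin\Sigma$, and the K\"ahler cones of these fibers are invariant under parallel transport. In particular, if $S$ is a curve, at most countably many fibers are non-K\"ahler.
\end{thm}

An irreducible singular base reduces to its regular locus: openness on a resolution shows that this locus contains a K\"ahler fiber. So Theorem \ref{thm:intro} proves Conjecture \ref{conj:DP} as stated when $\dim S=1$, for fibers of any dimension. Two points are not settled. When $\dim S\geq2$, we do not show that the exceptional submanifolds lie in closed analytic subsets. We also do not address the further expectation in \cite{DP04} that the exceptional fibers belong to Fujiki's class $\mathscr C$.

It follows from the theorem that the K\"ahler locus is a connected dense open set, on which all plurigenera are constant by \cite{HL}; see Corollary \ref{cor:main}.

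The proof requires a way to recognize K\"ahler classes on a manifold that is not known to have any. The following criterion provides one.

\begin{thm}[see Theorem \ref{thm:criterion}]
Let $M$ be a compact complex manifold and $\alpha$ a real Bott--Chern $(1,1)$-class. Let $\rho:\widehat M\to M\times M$ be the blow-up of the diagonal, with exceptional divisor $E$. Then $\alpha$ contains a K\"ahler form if and only if $\rho^*(\mathrm{pr}_1^*\alpha+\mathrm{pr}_2^*\alpha)-\varepsilon[E]$ is nef for some $\varepsilon>0$.
\end{thm}

The main results that we use from elsewhere are:
\begin{itemize}
\item the numerical characterization of the K\"ahler cone \cite{DP04} and Yau's theorem \cite{Yau78}, both applied only to fibers already known to be K\"ahler;
\item Siu's analyticity theorem for Lelong numbers \cite{Siu74} and Demailly's regularization theorem \cite{Dem92};
\item the countability of the Douady space \cite{Fuj79}.
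\end{itemize}

Here is an outline of the argument. Two things could go wrong at the boundary of the K\"ahler locus.

First, a limit of K\"ahler classes might contain no K\"ahler form. To exclude this at a very general point, we transport a K\"ahler class on the blow-up of the diagonal. In the limit we obtain a quasi-psh function $\psi(x,y)$ with a logarithmic pole along the diagonal. The normalized slices $\psi(x,\cdot)$ define a map to a compact space of quasi-psh functions. By Siu's theorem, each fiber of this map lies in a proper analytic subset, which has a K\"ahler neighborhood by induction. We glue these local forms with a partition of unity on the function space. The gluing imitates the classical construction of a K\"ahler form on a fiber space over a K\"ahler base. The use of a Seshadri-type criterion on very general fibers parallels \cite{Kol21}.

Second, the Hodge decomposition of $H^2$ might degenerate along a real hypersurface, so that the transported classes have no limit. We consider the least mass $\mm(t)$ of a K\"ahler class of volume one. It satisfies $\Delta\mm\leq C\mm$, whereas a degeneration at $t_1$ would force $\mm(t)\geq c|t-t_1|^{-1/n}$, where $n=\dim X_t$. These two estimates are incompatible.

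\section{Preparations}

All manifolds are second countable. From now on $\pi:X\to S$ is a family over a connected manifold with at least one K\"ahler fiber. We assume that $n=\dim X_t\geq2$, since curves are K\"ahler.

\subsection{Quasi-psh functions}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and normalize Lelong numbers by $\nu(\log|z|^2,0)=1$. Let $Y$ be a compact connected complex manifold with a smooth real $(1,1)$-form $\theta$. We write $\PSH(Y,\theta)$ for the set of quasi-psh functions $\varphi\not\equiv-\infty$ with $\theta+dd^c\varphi\geq0$, and $\theta\boxplus\theta=\mathrm{pr}_1^*\theta+\mathrm{pr}_2^*\theta$. The following standard facts require no K\"ahler hypothesis.

\begin{enumerate}
\item[(P1)] The set of $\varphi\in\PSH(Y,\theta)$ with $\sup\varphi=0$ is compact in $L^1$. More generally, suppose that $Y_{t_j}\to Y_t$ are fibers of a family, $\theta_j\to\theta$ smoothly, and $\varphi_j\in\PSH(Y_{t_j},\theta_j)$ has supremum $0$. Then a subsequence converges in $L^1_{\rm loc}$, in holomorphic product charts, to an element of $\PSH(Y_t,\theta)$. Indeed, convergence to $-\infty$ in one chart would spread to all charts by connectedness.
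\item[(P2)] The Lelong number $\nu(\varphi,y)$ is upper semicontinuous in $(\varphi,y)$ for this convergence. For $\varepsilon>0$, the set $\{\nu(\varphi,\cdot)\geq\varepsilon\}$ is a proper analytic subset \cite{Siu74}.
\item[(P3)] If $\theta$ is closed and $\theta+dd^c\varphi$ dominates a Hermitian form, then the same holds for some quasi-psh function that is smooth outside a proper analytic subset \cite{Dem92}.
\item[(P4)] For every proper analytic subset $Z$ there is a quasi-psh function that is smooth outside $Z$ and tends to $-\infty$ along $Z$ \cite[Lemma 2.1]{DP04}.
\end{enumerate}

\subsection{Thin sets and deformations of subvarieties}
Let $\Sigma$ be thin, and let $a,b\notin\Sigma$ lie in a coordinate ball. The real cones over $\Sigma$ with vertices $a$ and $b$ have measure zero. So for almost every $c$, the broken segment from $a$ to $c$ to $b$ avoids $\Sigma$. Hence $\Omega\setminus\Sigma$ is dense and path connected for every connected open set $\Omega$.

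A \emph{resolution} of a compact irreducible space $Z$ will mean a bimeromorphic morphism $\mu:Y\to Z$ from a compact manifold such that $-D$ is $\mu$-ample for some effective divisor $D$, possibly zero. Resolutions by blow-ups have this property.

\begin{lem}\label{lem:deform}
There is a thin set $\Sigma(\pi)\subset S$ with the following property. If $t\notin\Sigma(\pi)$ and $Z\subset X_t$ is an irreducible analytic subset, there are a neighborhood $B$ of $t$, a family $Y\to B$, and a morphism $\mu:Y\to X$ over $B$ such that $\mu_t:Y_t\to Z$ is a resolution.
\end{lem}

\begin{proof}
The reduced relative Douady space $\mathscr D$ of $X/S$ is second countable \cite{Fuj79}. Let $\mathscr D'$ be a relatively compact connected open subset of a locally closed submanifold of $\mathscr D$. Resolve the reduced universal subspace over $\mathscr D'$ by finitely many blow-ups. By generic smoothness and Remmert's theorem, outside a nowhere dense analytic subset of $\mathscr D'$ the result is smooth over $\mathscr D'$ and restricts to a resolution on each fiber. By induction on dimension, $\mathscr D$ is covered by countably many locally closed submanifolds $\mathscr D_i$ carrying such simultaneous resolutions.

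Let $\Sigma(\pi)$ be the union of the sets of critical values of the maps $\mathscr D_i\to S$. Each critical locus is a countable union of manifolds on which the map has constant rank less than $\dim S$. Hence $\Sigma(\pi)$ is thin. If $t\notin\Sigma(\pi)$ and $[Z]\in\mathscr D_i$, then $\mathscr D_i\to S$ has a local section through $[Z]$, and we pull back by this section.
\end{proof}

\subsection{K\"ahler classes along a path}
By \cite{KS60}, a K\"ahler form on one fiber extends to a smooth family of K\"ahler forms on nearby fibers, and the K\"ahler cones form an open subset of the bundle of real $(1,1)$-classes. We also need the following theorem.

\begin{thm}[{\cite[Theorem 0.1]{DP04}}]\label{thm:DP}
The K\"ahler cone of a compact K\"ahler manifold is a connected component of the set of real $(1,1)$-classes $\alpha$ such that $\int_Z\alpha^{\dim Z}>0$ for every irreducible analytic subset $Z$.
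\end{thm}

Case (b) of the next lemma is the argument of \cite[Section 5]{DP04}. Case (a) is a variant in which volumes can only increase.

\begin{lem}\label{lem:transport}
Let $t(s)$, $0\leq s\leq1$, be a path in $S\setminus\Sigma(\pi)$ along which all fibers are K\"ahler, and identify their cohomology groups along the path. Let $\alpha_s\in H^{1,1}(X_{t(s)},\R)$ be continuous in $s$, with $\alpha_0$ K\"ahler. Assume one of the following.
\begin{enumerate}
\item[(a)] $\alpha_s=\alpha_0+\tau_s+\bar\tau_s$, where $\tau_s\in H^{2,0}(X_{t(0)})$.
\item[(b)] The data are piecewise smooth and $d\alpha_s/ds\in (H^{2,0}\oplus H^{0,2})(X_{t(s)})$.
\end{enumerate}
Then every $\alpha_s$ is K\"ahler. In case (a) we also have
\begin{equation}\label{eq:volume}
 \alpha_s^n\geq\alpha_0^n+n(n-1)\,\tau_s\bar\tau_s\alpha_0^{n-2}.
\end{equation}
\end{lem}

\begin{proof}
Fix a real homology class $z$ of degree $2p>0$. Consider the set of $s$ for which $z$ is the class of a nonzero effective cycle in $X_{t(s)}$. It is open by Lemma \ref{lem:deform}. It is closed by Bishop's compactness theorem, because the volume of such a cycle for a local family of K\"ahler forms depends only on $z$ and, continuously, on the fiber. Thus the set of effective classes does not depend on $s$.

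We claim that $\alpha_s^p\cdot z>0$ for every effective class $z$. In case (b) this number is constant, since its derivative vanishes for reasons of type. In case (a), represent $z$ by a cycle $Z$ in $X_{t(0)}$ and $\alpha_0$ by a K\"ahler form $\omega$. Then
\[
 \alpha_s^p\cdot z=\sum_{0\leq 2k\leq p}\frac{p!}{k!\,k!\,(p-2k)!}
 \int_Z\tau_s^k\wedge\bar\tau_s^k\wedge\omega^{p-2k}.
\]
All terms are nonnegative and the first is positive. This proves the claim and \eqref{eq:volume}.

The set of $s$ for which $\alpha_s$ is K\"ahler is open. Let $s$ be a limit of points $s_j$ of this set. Choose a K\"ahler class $\beta$ on $X_{t(s)}$ and K\"ahler classes $\beta_j\to\beta$ on $X_{t(s_j)}$. For effective $z$ we have $\alpha_{s_j}^k\beta_j^{p-k}\cdot z>0$, so $\alpha_s^k\beta^{p-k}\cdot z\geq0$. Therefore
\[
 (\alpha_s+\lambda\beta)^p\cdot z\geq\alpha_s^p\cdot z>0\qquad(\lambda\geq0).
\]
The class $\alpha_s+\lambda\beta$ is K\"ahler for large $\lambda$. By Theorem \ref{thm:DP}, so is $\alpha_s$.
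\end{proof}

Let $\widehat\pi:\widehat X\to S$ be the blow-up of the diagonal in $X\times_SX$. This is again a family, and $\widehat X_t$ is K\"ahler whenever $X_t$ is. Both lemmas apply to it.

\subsection{The Hodge filtration in degree two}\label{ss:hodge}
Remove from $S$ the proper analytic subset where some Hodge number is not minimal. On the remaining connected open set, $\pi_*\Omega^p_{X/S}$ and $R^2\pi_*\mathscr O_X$ are vector bundles with the expected fibers. The relative differential $\pi_*\Omega^2_{X/S}\to\pi_*\Omega^3_{X/S}$ vanishes on the K\"ahler locus, hence everywhere. We obtain holomorphic bundle maps
\[
 \pi_*\Omega^2_{X/S}\longrightarrow R^2\pi_*\C\otimes\mathscr O_S
 \longrightarrow R^2\pi_*\mathscr O_X
\]
with zero composite. At K\"ahler fibers the first is injective and the second is surjective.

Let $S^0$ be the locus where both maps have these properties. It is open and connected, and its complement is thin. Over $S^0$, let $F^2$ be the image of the first map and $F^1$ the kernel of the second. These are holomorphic subbundles, $F^2\subset F^1$, and their ranks add up to $b_2(X_t)$. At K\"ahler fibers they form the Hodge filtration. We fix the thin set
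\begin{equation}\label{eq:Sigma}
 \Sigma=(S\setminus S^0)\cup\Sigma(\pi)\cup\Sigma(\widehat\pi).
\end{equation}

Over a coordinate ball, identify the groups $H^2(X_t,\R)$ with one Euclidean space $H$, and give $H_\C$ the induced Hermitian norm.

\begin{defn}
A point $t\in S^0$ is \emph{pure} if $H_\C=F^1_t\oplus\overline{F^2_t}$. A coordinate ball in $S^0$ is \emph{small} if, for all of its points $t_0,t$, we have $H_\C=F^1_t\oplus\overline{F^2_{t_0}}$, and the projection
\[
 q_{t_0,t}:H_\C\to\overline{F^2_{t_0}}
\]
with kernel $F^1_t$ has norm less than $1/2$ on $F^2_{t_0}$.
\end{defn}

The non-pure points form a closed real analytic subset of $S^0$, and none of them has a K\"ahler fiber. Every pure point lies in a small ball. For $t_0,t$ in a small ball and $\alpha\in H\cap F^1_{t_0}$, the equation
\begin{equation}\label{eq:tau}
 \bar\tau_t+q_{t_0,t}\tau_t=-q_{t_0,t}\alpha
\end{equation}
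has a unique solution $\tau_t\in F^2_{t_0}$. It is smooth in $(t_0,t)$, real linear in $\alpha$, and zero for $t=t_0$. Equation \eqref{eq:tau} says that
\[
 \alpha_t:=\alpha+\tau_t+\bar\tau_t\in H\cap F^1_t .
\]
We call $\alpha_t$ the \emph{affine transport} of $\alpha$.

\begin{lem}\label{lem:rep}
Over a coordinate ball in $S^0$ there are real $(1,1)$-forms $\theta_t(\alpha)$ on $X_t$, smooth in $t$ and linear in $\alpha\in H$, such that $\theta_t(\alpha)$ is closed and represents $\alpha$ whenever $\alpha\in F^1_t$.
\end{lem}

\begin{proof}
Trivialize the family smoothly, and choose closed real representatives $a(\alpha)$ linearly in $\alpha$. Fix a smooth family of Hermitian metrics. As $h^{0,2}$ is constant, the Green operator $G_t$ of the $\bar\partial_t$-Laplacian on $(0,2)$-forms is smooth in $t$ \cite{KS60}. Put
\[
 b_t=\bar\partial_t^*G_t\bigl(a(\alpha)^{0,2}_t\bigr),\qquad
 \theta_t(\alpha)=\bigl(a(\alpha)-d(b_t+\bar b_t)\bigr)^{1,1}_t .
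\]
If $\alpha\in F^1_t$, then $a(\alpha)^{0,2}_t$ is $\bar\partial_t$-exact and equals $\bar\partial_tb_t$. So $a(\alpha)-d(b_t+\bar b_t)$ is already of type $(1,1)$.
\end{proof}

\section{A K\"ahler criterion from poles along the diagonal}

In this section $M$ is any compact connected complex manifold, $\gamma$ is a Hermitian form, and $\theta$ is a smooth closed real $(1,1)$-form. Call an analytic subset $Z\subset M$ \emph{$\theta$-positive} if there is $v\in C^\infty(M)$ such that $\theta+dd^cv>0$ on a neighborhood of $Z$. Finite sets are $\theta$-positive.

\begin{prop}\label{prop:glue}
Let $\mu:Y\to M$ be a holomorphic map from a compact connected manifold. Assume that:
\begin{enumerate}
\item $\mu(Z)$ is $\theta$-positive for every analytic subset $Z\subsetneq Y$;
\item there are $\varepsilon>0$ and $\psi\in\PSH(Y\times Y,\mu^*\theta\boxplus\mu^*\theta)$ such that $\nu(\psi,(x,x))\geq\varepsilon$ for all $x\in Y$.
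\end{enumerate}
Then $\mu^*\theta+dd^c\varphi\geq\delta\mu^*\gamma$ for some quasi-psh function $\varphi$ on $Y$ and some $\delta>0$.
\end{prop}

\begin{proof}
We write $\theta$ and $\gamma$ for their pullbacks to $Y$. Fix a smooth volume form $dV$ on $Y$.

\emph{Step 1: a partition of unity on a space of functions.}
By (P1), the set
\[
 \mathscr P=\Bigl\{p\in\PSH(Y,\theta):\int_Ye^p\,dV=1\Bigr\}
\]
is compact in $L^1$. For $p\in\mathscr P$ put $Z(p)=\{\nu(p,\cdot)\geq\varepsilon\}$. By (P2), this is a proper analytic subset, and the condition $Z(p)\subset W$ is open in $p$ for every open $W\subset Y$. By (1) and compactness, there are finitely many open sets $W_i\subset Y$, smooth functions $v_i$ pulled back from $M$, and $c>0$ such that
\begin{equation}\label{eq:local}
 \theta+dd^cv_i\geq c\gamma\quad\text{on }W_i,
\end{equation}
and such that the open sets $O_i=\{p:Z(p)\subset W_i\}$ cover $\mathscr P$. Since $v_i$ comes from $M$, we have $dv_i\wedge d^cv_i\leq C\gamma$ on all of $Y$.

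The functions $p\mapsto\log\int_Y\chi e^pdV$, with $\chi$ smooth and positive, are continuous and separate the points of $\mathscr P$. By compactness, finitely many of them separate all pairs whose distance is at least half a Lebesgue number of the cover $(O_i)$. We thus get a continuous map
\[
 \Phi:\mathscr P\to\R^N,\qquad
 \Phi(p)=\Bigl(\log\int_Y\chi_je^p\,dV\Bigr)_{1\leq j\leq N},
\]
each fiber of which lies in some $O_i$. The open sets $\R^N\setminus\Phi(\mathscr P\setminus O_i)$ therefore cover $\Phi(\mathscr P)$. Choose smooth functions $\kappa_i\geq0$ with compact support in these sets and with $\sum_i\kappa_i=1$ on $\Phi(\mathscr P)$. Then
\begin{equation}\label{eq:support}
 \kappa_i(\Phi(p))>0\ \Longrightarrow\ Z(p)\subset W_i .
\end{equation}

\emph{Step 2: the slices of $\psi$.}
Put $\chi_0=1$ and
\[
 u_j(x)=\log\int_Y\chi_j(y)e^{\psi(x,y)}\,dV(y),\qquad 0\leq j\leq N.
\]
An integral of logarithmically psh functions is logarithmically psh, so $u_j\in\PSH(Y,\theta)$. These functions may be unbounded. However, they are finite on the same set of full measure, and the differences $w_j=u_j-u_0$ are bounded there. Write $w=(w_1,\dots,w_N)$.

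If $u_0(x)>-\infty$, then $p_x=\psi(x,\cdot)-u_0(x)$ belongs to $\mathscr P$, and $\Phi(p_x)=w(x)$. Restriction does not decrease Lelong numbers, so (2) gives $x\in Z(p_x)$. By \eqref{eq:support}, $\kappa_i(w(x))>0$ implies $x\in W_i$. Hence \eqref{eq:local} yields
\begin{equation}\label{eq:ae}
 \theta+\sum_i\kappa_i(w)\,dd^cv_i\geq c\gamma\quad\text{almost everywhere on }Y.
\end{equation}

\emph{Step 3: absorbing the derivatives of the partition of unity.}
Set
\[
 f=\sum_i\kappa_i(w)v_i,\qquad L=\log\sum_{j=0}^Ne^{u_j}.
\]
We first compute for arbitrary smooth local $\theta$-psh functions $u_j$ whose differences $w_j$ satisfy the bounds of Step 2. Put $T_j=\theta+dd^cu_j\geq0$ and
\[
 R=\sum_{j=0}^NT_j+\sum_{j=1}^Ndw_j\wedge d^cw_j .
\]
The weights $a_j=e^{u_j-L}$ are bounded below by a constant $a>0$. Thus
\[
 \theta+dd^cL=\sum_ja_jT_j+\sum_{j<k}a_ja_k\,d(u_j-u_k)\wedge d^c(u_j-u_k)\geq a^2R.
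\]
On the other hand,
\begin{align*}
 dd^cf={}&\sum_i\kappa_i(w)\,dd^cv_i
 +\sum_{i,j}\partial_j\kappa_i(w)\,(dw_j\wedge d^cv_i+dv_i\wedge d^cw_j)\\
 &+\sum_{i,j}v_i\,\partial_j\kappa_i(w)\,(T_j-T_0)
 +\sum_{i,j,k}v_i\,\partial_j\partial_k\kappa_i(w)\,dw_j\wedge d^cw_k .
\end{align*}
By Cauchy--Schwarz, the second sum is at least $-\frac c2\gamma-CR$. The last two sums are at least $-CR$. Hence there is a constant $K>0$, depending on the $u_j$ only through the bound for $w$, such that
\begin{equation}\label{eq:absorb}
 (K+1)\theta+dd^c(KL+f)\geq\theta+\sum_i\kappa_i(w)\,dd^cv_i-\frac c2\gamma .
\end{equation}

Now return to the functions of Step 2. In a chart write $\theta=dd^ch$, and replace $u_j$ by $(u_j+h)*\eta_r-h$, where $\eta_r$ is a radial mollifier. These functions are smooth and $\theta$-psh. Their differences $w_j*\eta_r$ satisfy the same bounds and converge to $w_j$ almost everywhere. Letting $r\to0$ shows that \eqref{eq:absorb} holds for the original $u_j$ in the sense of currents. By \eqref{eq:ae}, its right side is at least $\frac c2\gamma$. So $(KL+f)/(K+1)$ agrees almost everywhere with a quasi-psh function $\varphi$ as required.
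\end{proof}

Recall that a Bott--Chern class is \emph{nef} if, for a fixed Hermitian form $\gamma$ and each $\eta>0$, it has a smooth representative bounded below by $-\eta\gamma$. Let $\rho:\widehat M\to M\times M$ be the blow-up of the diagonal, with exceptional divisor $E$.

\begin{thm}\label{thm:criterion}
The following conditions are equivalent.
\begin{enumerate}
\item $\theta+dd^cv$ is a K\"ahler form for some $v\in C^\infty(M)$.
\item The class $\rho^*[\theta\boxplus\theta]-\varepsilon[E]$ is nef for some $\varepsilon>0$.
\item Every irreducible analytic subset $Z\subset M$ of positive dimension, including $M$, has a resolution $\mu:Y\to Z$ satisfying condition (2) of Proposition \ref{prop:glue}.
\end{enumerate}
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$. The class is K\"ahler for small $\varepsilon$.

$(2)\Rightarrow(3)$. Let $s_E$ be the canonical section of $\mathscr O(E)$. Choose a metric on $\mathscr O(E)$, with Chern form $\theta_E$, and $\varepsilon_0>0$ such that $\widehat\gamma=\rho^*(\gamma\boxplus\gamma)-\varepsilon_0\theta_E$ is positive. For $\eta>0$ choose a smooth $f_\eta$ with
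\[
 \rho^*(\theta\boxplus\theta)-\varepsilon\theta_E+dd^cf_\eta\geq-\eta\widehat\gamma .
\]
Then $f_\eta+(\varepsilon+\eta\varepsilon_0)\log|s_E|^2$ descends to a $(\theta+\eta\gamma)\boxplus(\theta+\eta\gamma)$-psh function on $M\times M$. It is finite off the diagonal and has Lelong number at least $\varepsilon$ on it. Pull it back to $Y\times Y$ and subtract its supremum there. By (P1) and (P2), a limit as $\eta\to0$ has the required properties.

$(3)\Rightarrow(1)$. We show by induction on $d$ that every analytic subset $Z\subset M$ of dimension $d$ is $\theta$-positive. The case $d=0$ is clear.

Let $d>0$, and let $\mu:Y\to Z$ be the resolution given by (3) of a component of dimension $d$. The induction hypothesis gives condition (1) of Proposition \ref{prop:glue}. Hence $\mu^*\theta+dd^c\varphi\geq\delta\mu^*\gamma$ for some $\varphi$. Let $D$ be effective with $-D$ relatively ample. Adding a small multiple of $\log|s_D|^2$, for a suitable metric, makes this current dominate a Hermitian form on $Y$. By (P3) we may assume that its potential is smooth outside a proper analytic subset.

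The rest is the gluing argument of \cite[Proposition 3.3]{DP04}. Carry out the construction above on each component of dimension $d$. We obtain an analytic subset $Z'\subset Z$ of dimension less than $d$, containing the singular locus and the other components, and a smooth function $f$ on $Z\setminus Z'$. This function is bounded above, and $\theta+dd^cf\geq\delta'\gamma$ on $Z\setminus Z'$ for some $\delta'>0$. By (P4), after decreasing $\delta'$, we may arrange that $f\to-\infty$ along $Z'$.

Extend $f$ smoothly to a neighborhood of the submanifold $Z\setminus Z'$, and add the squared distance to $Z$ times a sufficiently large smooth function. The resulting function $F$ satisfies $\theta+dd^cF>0$ near $Z\setminus Z'$. By induction there is a smooth $v'$ with $\theta+dd^cv'>0$ on a neighborhood $W$ of $Z'$. Choose $C$ so that $v'-C<f-1$ on the compact set $Z\setminus W$.

Near $Z\setminus Z'$, let $v$ be a regularized maximum of $F$ and $v'-C$ that equals the maximum where the two differ by at least $1$. Near $Z'$, let $v=v'-C$. Since $f\to-\infty$ along $Z'$, the two definitions have the same germ at points of $Z$ close to $Z'$. They therefore define a smooth function near $Z$. It equals $F$ near $Z\setminus W$, and both functions are strictly $\theta$-psh near $(Z\setminus Z')\cap W$. So $\theta+dd^cv>0$ near $Z$, and a cutoff completes the induction. The case $Z=M$ is (1).
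\end{proof}

\section{Extension of the K\"ahler property through pure fibers}

We return to the family $\pi$ and the thin set $\Sigma$ of \eqref{eq:Sigma}.

\begin{prop}\label{prop:spread}
Let $\Omega$ be a connected component of the set of pure points. If one fiber over $\Omega$ is K\"ahler, then every fiber over $\Omega\setminus\Sigma$ is K\"ahler.
\end{prop}

\begin{proof}
By openness, some fiber over $\Omega\setminus\Sigma$ is K\"ahler. Suppose that another is not. Join the two points by a path in $\Omega\setminus\Sigma$, and stop at the first non-K\"ahler fiber. Keeping only a final piece, we get a path $t(s)$, $0\leq s\leq1$, which lies in a small ball and avoids $\Sigma$. The fiber $X_{t(s)}$ is K\"ahler for $s<1$ and not for $s=1$. In this proof we index fibers by $s$.

Choose a K\"ahler class $\alpha_0$ on $X_0$ so large that $\rho^*(\alpha_0\boxplus\alpha_0)-[E]$ is K\"ahler on $\widehat X_0$. Its affine transport $\alpha_s=\alpha_0+\tau_s+\bar\tau_s$ is defined and continuous on the closed interval $[0,1]$. By Lemma \ref{lem:rep}, the forms $\theta_s=\theta_{t(s)}(\alpha_s)$ are closed, and they converge smoothly to $\theta_1$ as $s\to1$. Put
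\[
 \widehat\alpha_s=\rho^*(\alpha_s\boxplus\alpha_s)-[E]
 =\widehat\alpha_0+\widehat\tau_s+\overline{\widehat\tau_s},
 \qquad \widehat\tau_s=\rho^*(\tau_s\boxplus\tau_s)\in H^{2,0}(\widehat X_0).
\]
Lemma \ref{lem:transport}(a), applied to $\widehat\pi$, shows that $\widehat\alpha_s$ is K\"ahler for all $s<1$. By the $\partial\bar\partial$-lemma on $\widehat X_s$, there is for each $s<1$ a function
\[
 \psi_s\in\PSH(X_s\times X_s,\theta_s\boxplus\theta_s),\qquad
 \psi_s(x,y)=\log\operatorname{dist}(x,y)^2+O(1).
\]
We need no uniformity of the $O(1)$ term in $s$.

Let $Z\subset X_1$ be irreducible of positive dimension. Since $t(1)\notin\Sigma(\pi)$, Lemma \ref{lem:deform} gives a family of maps $\mu_s:Y_s\to X_s$, for $s$ near $1$, such that $\mu_1$ resolves $Z$. These maps are nonconstant, so $\psi_s\circ(\mu_s\times\mu_s)\not\equiv-\infty$. This function is psh with respect to $\mu_s^*\theta_s\boxplus\mu_s^*\theta_s$, and it has Lelong number at least $1$ at every point of the diagonal.

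Subtract its supremum over $Y_s\times Y_s$ and let $s\to1$. By (P1) and (P2), a subsequence converges to a $\mu_1^*\theta_1\boxplus\mu_1^*\theta_1$-psh function on $Y_1\times Y_1$ with Lelong number at least $1$ along the diagonal. Thus $(X_1,\theta_1)$ satisfies condition (3) of Theorem \ref{thm:criterion}. So $X_1$ is K\"ahler, a contradiction.
\end{proof}

\section{The K\"ahler property of very general fibers}

It remains to prove that every point of $S^0$ is pure. Fix a ball $B$ that is relatively compact in a coordinate ball of $S^0$. In this section $C$ and $c$ denote positive constants that are uniform over $B$.

Choose a smooth family of Hermitian forms $\gamma_t$ with $dd^c\gamma_t^{n-1}=0$. Such a family exists by Gauduchon's theorem \cite{Gau77}: the conformal factor spans the one-dimensional kernel of an elliptic operator, so it can be chosen smoothly in $t$. Define
\[
 \ell_t(\alpha)=\int_{X_t}\theta_t(\alpha)\wedge\gamma_t^{n-1}\qquad(\alpha\in H).
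\]
These linear forms are smooth in $t$ on a neighborhood of $\overline B$. If $\alpha$ is the class of a K\"ahler form $\omega$ on $X_t$, the $\partial\bar\partial$-lemma gives $\ell_t(\alpha)=\int_{X_t}\omega\wedge\gamma_t^{n-1}$. This mass bounds the integrals of $\omega$ against fixed closed forms. By Poincar\'e duality,
\begin{equation}\label{eq:norm}
 \|\alpha\|\leq C\ell_t(\alpha)\quad\text{for every K\"ahler class }\alpha\text{ on }X_t .
\end{equation}

The next lemma is a quantitative Hodge--Riemann inequality. Its use of Yau's theorem is in the spirit of Chiose \cite{Chi16} and Popovici \cite{Pop16}.

\begin{lem}\label{lem:HR}
If $t\in B$, $\alpha$ is a K\"ahler class on $X_t$, and $\sigma\in F^2_t$, then
\[
 \sigma\bar\sigma\alpha^{n-2}\geq c\,\frac{\alpha^n}{\ell_t(\alpha)^2}\,\|\sigma\|^2 .
\]
\end{lem}

\begin{proof}
Write $\gamma=\gamma_t$, and regard $\sigma$ as a holomorphic form. By \cite{Yau78}, there is a K\"ahler form $\omega\in\alpha$ with $\omega^n=(\alpha^n/\int\gamma^n)\gamma^n$. Put $T=\tr_\gamma\omega$, so that $\omega\leq T\gamma$ and $\int T\gamma^n=n\ell_t(\alpha)$. For a dimensional constant $c_n>0$,
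\[
 \sigma\bar\sigma\alpha^{n-2}=c_n\int|\sigma|^2_\omega\,\omega^n
 \geq c\,\alpha^n\int\frac{|\sigma|_\gamma^2}{T^2}\,\gamma^n
 \geq c\,\alpha^n\,\frac{\bigl(\int|\sigma|_\gamma^{2/3}\gamma^n\bigr)^3}{\bigl(\int T\gamma^n\bigr)^2}.
\]
The last step is H\"older's inequality. The numerator of the last fraction is homogeneous of degree two in $\sigma$. It is continuous and positive on the unit sphere bundle of $F^2$ over $\overline B$, so it is at least $c\|\sigma\|^2$.
\end{proof}

\begin{prop}\label{prop:pure}
Every point of $S^0$ is pure.
\end{prop}

\begin{proof}
Let $\Omega$ be a component of the pure locus containing a K\"ahler fiber. Suppose that $\Omega\neq S^0$, and choose $B$ centered at a boundary point of $\Omega$ in $S^0$. Every boundary point of $\Omega$ in $B$ is non-pure. By Proposition \ref{prop:spread} we can define
\[
 \mm(t)=\inf\Bigl\{\frac{\ell_t(\alpha)}{(\alpha^n)^{1/n}}:
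 \alpha\text{ is a K\"ahler class on }X_t\Bigr\},
 \qquad t\in(B\cap\Omega)\setminus\Sigma .
\]
By \eqref{eq:norm}, $c\leq\mm(t)<\infty$.

\emph{Step 1: $\mm$ extends continuously to $B\cap\Omega$.}
Let $B'$ be a ball that is relatively compact in a small ball contained in $B\cap\Omega$. Constants $C'$ and the terms $O(\cdot)$ below may depend on $B'$, but not on $t_0$ or $\alpha$.

Take $t_0\in B'\setminus\Sigma$ and a K\"ahler class $\alpha$ on $X_{t_0}$ with $\ell_{t_0}(\alpha)=1$. Then $\|\alpha\|\leq C$. Let $\alpha_t=\alpha+\tau_t+\bar\tau_t$ be its affine transport. Every $t\in B'\setminus\Sigma$ is joined to $t_0$ by a path in $B'\setminus\Sigma$, and all fibers along this path are K\"ahler. By Lemmas \ref{lem:transport} and \ref{lem:HR}, the class $\alpha_t$ is K\"ahler and $\alpha_t^n\geq\alpha^n(1+c\|\tau_t\|^2)$. Hence
\begin{equation}\label{eq:compare}
 \mm(t)\leq(\alpha^n)^{-1/n}\,\ell_t(\alpha_t)\,\bigl(1+c\|\tau_t\|^2\bigr)^{-1/n}.
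\end{equation}
Since $\ell_t(\alpha_t)\leq1+C'|t-t_0|$, taking the infimum over $\alpha$ gives
$\mm(t)\leq(1+C'|t-t_0|)\,\mm(t_0)$.
By symmetry, $\log\mm$ is Lipschitz on $B'\setminus\Sigma$. So $\mm$ extends continuously, and \eqref{eq:compare} holds for all $t\in B'$.

\emph{Step 2: a differential inequality.}
Keep $t_0$ and $\alpha$, and let $t=t_0+\zeta\xi$, where $\xi$ is a unit vector and $\zeta\in\C$. The function $h(\zeta)=-q_{t_0,t}\alpha$ is holomorphic and vanishes at $0$. Put $\lambda=\|h'(0)\|\leq C'$.

If $\sigma(t)$ is a holomorphic section of $F^2$, then $q_{t_0,t}\sigma(t)=0$. By Griffiths transversality at the K\"ahler fiber $X_{t_0}$, the derivative of $\sigma$ at $t_0$ lies in $F^1_{t_0}$. Differentiating the identity therefore shows that the restriction of $q_{t_0,t}$ to $F^2_{t_0}$ is $O(|\zeta|^2)$. By \eqref{eq:tau},
\[
 \bar\tau_t=h(\zeta)+O(|\zeta|^3),\qquad
 \alpha_t=\alpha+h+\bar h+O(|\zeta|^3).
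\]

Let $A_r$ denote the average over the circle $|\zeta|=r$. We have $A_r\ell_t(\alpha)\leq1+Cr^2$. The function $\ell_{t_0}(h+\bar h)$ is harmonic and has average zero. Finally, $\|\ell_t-\ell_{t_0}\|\leq Cr$ and $\|h\|=\lambda r+O(r^2)$ on the circle. It follows that
\[
 A_r\,\ell_t(\alpha_t)\leq1+C(1+\lambda)r^2+C'r^3,
\]
while on the circle
\[
 \bigl(1+c\|\tau_t\|^2\bigr)^{-1/n}\leq1-\frac cn\lambda^2r^2+C'r^3 .
\]
The number $\lambda$ may become large near the boundary of $\Omega$. However, $C\lambda-\frac cn\lambda^2$ is bounded above independently of $\lambda$. Averaging \eqref{eq:compare} and taking the infimum over $\alpha$, we get for small $r$
\[
 A_r\mm\leq(1+C_0r^2+C'r^3)\,\mm(t_0),
\]
where $C_0$ depends on $B$ but not on $B'$. By continuity this holds for $t_0\in\Sigma$ as well. Jensen's inequality gives $A_r\log\mm\leq\log\mm(t_0)+C_0r^2+C'r^3$. Letting $r\to0$, we conclude that
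\begin{equation}\label{eq:super}
 \Delta\mm\leq4C_0\mm,\qquad \Delta\log\mm\leq4C_0
\end{equation}
in the sense of distributions, on the intersection of $B\cap\Omega$ with any complex line.

\emph{Step 3: growth at non-pure points.}
Let $t_1\in B$ be non-pure. Since the ranks of $F^1$ and $F^2$ are complementary, there is a unit vector $\sigma_1\in F^2_{t_1}$ with $\bar\sigma_1\in F^1_{t_1}$. For $t$ near $t_1$ we can therefore find a unit vector $\sigma\in F^2_t$ and a vector $\eta\in F^1_t$ with $\|\bar\sigma-\eta\|\leq C|t-t_1|$. If $\alpha$ is a K\"ahler class on $X_t$, then $\sigma\eta\alpha^{n-2}=0$ for reasons of type. Lemma \ref{lem:HR} and \eqref{eq:norm} give
\[
 c\,\frac{\alpha^n}{\ell_t(\alpha)^2}\leq\sigma(\bar\sigma-\eta)\alpha^{n-2}
 \leq C|t-t_1|\,\ell_t(\alpha)^{n-2}.
\]
Thus, for $t\in B\cap\Omega$ near $t_1$,
\begin{equation}\label{eq:growth}
 \mm(t)\geq c\,|t-t_1|^{-1/n}.
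\end{equation}

\emph{Step 4: the contradiction.}
By \eqref{eq:super}, the function $g=C_0|t|^2-\log\mm$ is psh on $B\cap\Omega$. By \eqref{eq:growth}, it tends to $-\infty$ at every boundary point of $\Omega$ in $B$. Its extension by $-\infty$ is therefore psh on $B$. Hence $B\setminus\Omega$ has no interior, so it is exactly the real analytic set of non-pure points of $B$.

Take a complex line through the center $t_1$ of $B$ that meets $B\cap\Omega$. Its intersection with $B\setminus\Omega$ is real analytic and polar. It contains no arc, so $t_1$ is an isolated point of it. For $x\ll0$, let $y(x)$ be the average of $\mm$ over the circle of radius $e^x$ about $t_1$ in this line. By \eqref{eq:super}, $y''\leq4C_0e^{2x}y$. The function $J=\exp(C_0e^{2x})$ satisfies $J''\geq4C_0e^{2x}J$. Hence
\[
 \bigl(J^2(y/J)'\bigr)'=Jy''-yJ''\leq0 .
\]
So $(y/J)'$ is bounded below as $x\to-\infty$, and $y$ grows at most linearly in $|x|$. But \eqref{eq:growth} gives $y(x)\geq ce^{|x|/n}$. This contradiction proves that $\Omega=S^0$.
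\end{proof}

By Proposition \ref{prop:pure}, the spaces $H\cap F^1_t$ form a smooth real vector bundle over $S^0$, with complement $\{\tau+\bar\tau:\tau\in F^2_t\}$. Let $\nabla^{1,1}$ be the connection on it obtained by projecting the Gauss--Manin connection.

\begin{thm}\label{thm:main}
Let $\pi:X\to S$ be a family over a connected complex manifold with one K\"ahler fiber, and let $\Sigma$ be the thin set \eqref{eq:Sigma}. Then $X_t$ is K\"ahler for every $t\notin\Sigma$. Parallel transport for $\nabla^{1,1}$, along any piecewise smooth path in $S^0$ with endpoints outside $\Sigma$, identifies the K\"ahler cones at the endpoints.
\end{thm}

\begin{proof}
The first assertion follows from Propositions \ref{prop:spread} and \ref{prop:pure}.

If the path avoids $\Sigma$, the second assertion is Lemma \ref{lem:transport}(b), applied in both directions. A general path can be approximated by broken segments that avoid $\Sigma$ and have the same endpoints, with convergence of the derivatives in $L^1$. The transport maps then converge. So transport sends the first K\"ahler cone into the closure of the second. Being a linear isomorphism, it sends it into the interior of that closure, which is the second K\"ahler cone. Reversing the path gives equality.
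\end{proof}

\begin{cor}\label{cor:main}
In the situation of Theorem \ref{thm:main}, the set $U$ of points with K\"ahler fiber is open, dense and connected. Any two K\"ahler fibers are symplectically deformation equivalent. All plurigenera, and hence the Kodaira dimension, are constant on $U$.
\end{cor}

\begin{proof}
The open set $U$ contains the dense path connected set $S\setminus\Sigma$. Along a smooth path in $U$, local families of K\"ahler forms can be glued by a partition of unity in the parameter, with prescribed forms at the endpoints. This gives the symplectic deformation. The last assertion follows by applying to $X|_U$ the invariance of plurigenera in connected families of compact K\"ahler manifolds \cite{HL}. That result is used nowhere else in this paper.
\end{proof}

\end{document}
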